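# Existence and boundedness of optimal shapes for the eigenvalues of the Stokes operator

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the minimization of the $k$-th eigenvalue of the Stokes operator among subsets of $\mathbb R^d$ of prescribed volume. We first derive a logarithmic bound on the pressure of an eigenfunction with bounded vorticity, which requires no regularity of the domain. This bound is then used to prove that minimizers exist for all $k\ge1$ and $d\ge2$, and that every minimizer is bounded. For $k=1$, this answers a question of De Philippis, Hirsch and Nahon. We finally show that the minimum equals the infimum over smooth domains, and that minimizers of the first eigenvalue satisfy a density estimate up to a logarithm.

## 1 Introduction

Slow motions of a viscous incompressible fluid in a container $\Omega\subset\mathbb R^d$, $d\ge2$, decay at rates given by the eigenvalues of the Stokes problem
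$$-\Delta u+\nabla p=\lambda u,\quad \operatorname{div}u=0\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega .$$
We ask whether there is a container of given volume for which the $k$-th rate is smallest. For a measurable set $\Omega$ of finite volume, let
$$\mathcal V(\Omega):=\{u\in H^1(\mathbb R^d;\mathbb R^d):\ \operatorname{div}u=0,\ u=0\text{ a.e. outside }\Omega\},$$
$$\lambda_i(\Omega):=\inf_{\substack{Z\subset\mathcal V(\Omega)\\ \dim Z=i}}\ \max_{u\in Z\setminus\{0\}}\frac{\int|\nabla u|^2}{\int|u|^2}.$$
We fix $k\ge1$, write $\Phi(\Omega):=\Phi(\lambda_1(\Omega),\dots,\lambda_k(\Omega))$, and study
$$F(V):=\inf\{\Phi(\Omega):\ \Omega\subset\mathbb R^d,\ |\Omega|=V\}.\tag{1.1}$$
Throughout, $\Phi$ is a function on $\{0<\lambda_1\le\dots\le\lambda_k\}$ such that, for some $c>0$,
$$\Phi\text{ is non-decreasing for the componentwise order},\qquad \Phi(t\lambda)=t\Phi(\lambda)\ \ (t>0),\qquad \Phi(\lambda)\ge c\lambda_k.\tag{1.2}$$
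The main examples are $\lambda_k$ and $\lambda_1+\dots+\lambda_k$. We set $\Phi(\Omega):=\infty$ if $\dim\mathcal V(\Omega)<k$.

For the Dirichlet Laplacian, Buttazzo and Dal Maso [5] proved that minimizers exist among the quasi-open subsets of a box. The box was removed by Bucur [3] and by Mazzoleni and Pratelli [17]. A bound on the diameter is central to both works, since a minimizing sequence may break into pieces that have to be put back side by side.

For the Stokes operator, Henrot, Mazari-Fouquer and Privat [11] proved that $\lambda_1$ has a quasi-open minimizer, and that the ball is not optimal for $d=3$. Recently, De Philippis, Hirsch and Nahon [7, Proposition 38] showed that the first eigenfunctions of a minimizer are Lipschitz continuous. They leave open whether a minimizer has to be bounded, since no non-degeneracy estimate is available. To our knowledge, existence was open for $k\ge2$.

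Let us explain the difficulty heuristically. In the scalar case, a thin part of the domain is removed by multiplying the eigenfunctions by a cut-off function. Here the flux has to be conserved. A pipe of radius $a$ with unit shear carries a flux of order $a^d$, and costs about $a^{d-1}$ per unit length in volume and dissipation. It cannot simply be interrupted. Connecting it to a return pipe at distance $R$ costs as much as one saves by removing a length $R$, however small $a$ is.

We follow the scheme by which Bella, Goldman and Zwicknagl [2] treat strained films on an unbounded substrate. As there is no box, dilations are admissible. They turn the volume constraint into a penalization and limit the number of components. Boundedness is then deduced from the Euler–Lagrange equations: a long thin tail forces a potential to vary more than optimality allows. In [2] this potential is the elastic displacement. Here it is the pressure, which drops by about $1/a$ per unit length along the pipe. The main new ingredient is the estimate
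$$|p|\lesssim\log\Big(2+\frac1{|u|}\Big),$$
which holds for every eigenfunction with bounded vorticity, whatever the shape of the domain (see Proposition 4.2).

With it, we prove that (1.1) has a minimizer and that all minimizers are bounded, for every $k$, every $d$ and every $\Phi$ satisfying (1.2) (see Theorem 5.1). On rough domains the Stokes eigenvalues have several non-equivalent definitions, and we show that they lead to the same value $F(V)$. For $\lambda_1+\dots+\lambda_k$, and in particular for $\lambda_1$, this value is attained in each of these senses by a bounded open set with at most $k$ components (see Proposition 5.3). For $k=1$ we also recover the missing non-degeneracy, in the form of a density estimate with a logarithmic loss (see Proposition 5.4). We do not address the smoothness of the boundary, and for general $\Phi$ we only show that minimizers are quasi-open.

Several tools are borrowed from other works. Minimizers with pieces at infinite distance appear in [13], and the ordering of cubes by mass in [10]. Multiple eigenvalues are handled by approximation and a maximum principle, in the spirit of [4, 15], and a given minimizer is selected by a penalization, as in [6]. The gradient bound rests on a dichotomy of the type used in [1, 8]. For $k=1$ this bound is the result of [7], and we include a proof because we need to track the constants. Integration between level sets of the total head pressure is a known device for the steady Navier–Stokes equations (see [14]).

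Section 2 collects notation and standard estimates. In Section 3 we solve a relaxed problem and study the regularity of its minimizers. Section 4 contains the estimates on the pressure and on the support. In Section 5 we prove the main theorem and derive further properties of minimizers.

## 2 Notation and preliminary results

We write $f\lesssim g$ if $f\le Cg$, where $C$ may change from line to line. The ball of center $x$ and radius $r$ is $B_r(x)$, and $\langle f\rangle_B$ is the mean of $f$ over $B$. A measurable set is called bounded if it is contained in a ball up to a null set.

Let $D$ be $\mathbb R^d$ or a unit cube. By Hölder's inequality and the embedding $H^1\subset L^{2d/(d-1)}$,
$$\int_E|f|^2\le C(d)\,|E|^{1/d}\,\|f\|^2_{H^1(D)}\qquad\text{for }E\subset D.\tag{2.1}$$
Hence $\mathcal V(\Omega)$ embeds compactly in $L^2$, and the finite $\lambda_i(\Omega)$ are eigenvalues with $L^2$-orthonormal eigenfunctions. The Faber–Krahn inequality gives $\lambda_1(\Omega)\gtrsim|\Omega|^{-2/d}$.

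The vorticity of a field $w$ is $\omega:=\nabla w-\nabla w^T$. If $w$ is solenoidal, that is, divergence free, then $\Delta w=\operatorname{div}\omega$. For $\lambda\ge0$, a solenoidal field $w\in H^1(O;\mathbb R^d)$ is called a *$\lambda$-solution* in the open set $O$ if
$$\int\nabla w:\nabla\varphi=\lambda\int w\cdot\varphi\qquad\text{for all solenoidal }\varphi\in C_c^\infty(O;\mathbb R^d).$$
By de Rham's theorem, there is then a single-valued pressure $p$ on $O$ with $-\Delta w+\nabla p=\lambda w$. Therefore
$$-\Delta\omega=\lambda\omega,\qquad \nabla p=\operatorname{div}\omega+\lambda w\qquad\text{in }O,\tag{2.2}$$
and $w$ and $p$ are smooth in $O$.

**Lemma 2.1.** *Let $w$ be a $\lambda$-solution in $B_r$, and let $A$ be a constant matrix. Then*
$$\sup_{B_{r/2}}\big(|\nabla w-A|+r|\nabla^2w|\big)\le C\big(\langle|\nabla w-A|^2\rangle_{B_r}^{1/2}+\lambda r^2|A|\big),$$
*where $C$ depends only on $d$ and on an upper bound for $\lambda r^2$.*

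*Proof.* Rescale to $r=1$. The field $z:=\omega-(A-A^T)$ solves $-\Delta z=\lambda z+\lambda(A-A^T)$. By interior estimates, $\|z\|_{C^3(B_{3/4})}$ is bounded by the right-hand side. It remains to apply interior estimates to $\Delta(\nabla w-A)=\nabla\operatorname{div}z$. ∎

**Lemma 2.2.** *Let $w\in H^1(\mathbb R^d;\mathbb R^d)$ be solenoidal with $\omega\in L^\infty$. Then, with constants depending only on $d$,*
$$\|w\|_{L^\infty}+[w]_{C^{0,1/2}}\lesssim\|w\|_{H^1}+\|\omega\|_{L^\infty},$$
$$|w(x)-w(y)|\lesssim r\big(\|\omega\|_{L^\infty}+|\langle\nabla w\rangle_{B_{r/2}(x)}|\big)\qquad\text{if }|x-y|=r.\tag{2.3}$$

*Proof.* Since $\Delta w=\operatorname{div}\omega$, the entries of $\nabla w$ are sums of double Riesz transforms of entries of $\omega\in L^2\cap L^\infty$. Thus $\|\nabla w\|_{L^{2d}}\lesssim\|\omega\|_{L^{2d}}$ and $[\nabla w]_{BMO}\lesssim\|\omega\|_{L^\infty}$. Morrey's inequality gives the first claim. With $A:=\langle\nabla w\rangle_{B_{r/2}(x)}$, the John–Nirenberg inequality yields $\langle|\nabla w-A|^{2d}\rangle_{B_{2r}(x)}^{1/(2d)}\lesssim\|\omega\|_{L^\infty}$. Morrey's inequality for $z\mapsto w(z)-Az$ then gives (2.3). ∎

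We extend $\Phi$ to a symmetric function on $(0,\infty)^k$, which is still non-decreasing. We call $\Phi$ *regular* if this extension is $C^2$ and all $\partial_i\Phi$ are positive. Every $\Phi$ can be approximated by regular ones:
$$\text{for each }\varepsilon>0\text{ there is a regular }\tilde\Phi\text{ satisfying (1.2) with }|\tilde\Phi-\Phi|\le\varepsilon\Phi.\tag{2.4}$$
Indeed, by (1.2), $\log\Phi$ is $1$-Lipschitz in the variables $\log\lambda_i$ for the maximum norm. It suffices to convolve $\Phi$ in these variables with a symmetric mollifier and to add a small multiple of $\sum_i\lambda_i$.

If $\Phi$ is regular, then $\Phi$ evaluated at the eigenvalues of a positive definite matrix is a $C^2$ function $f$ of that matrix. Its gradient at $\operatorname{diag}(\lambda)$ is $\operatorname{diag}(\xi)$, where $\xi_i:=\partial_i\Phi(\lambda)$ (see [16]). We apply this to $f(M^{-1/2}SM^{-1/2})$ and use the min-max principle to obtain the following.

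**Lemma 2.3.** *Let $\Phi$ be regular, $\lambda\in(0,\infty)^k$ and $\xi:=\nabla\Phi(\lambda)$. For $v_1,\dots,v_k\in\mathcal V(\Omega')$ set*
$$S_{ij}:=\int\nabla v_i:\nabla v_j,\qquad M_{ij}:=\int v_i\cdot v_j,\qquad e:=|S-\operatorname{diag}(\lambda)|+|M-\mathrm{Id}|.$$
*If $e$ is small enough, then*
$$\Phi(\Omega')\le\Phi(\lambda)+\sum_i\xi_i(S_{ii}-\lambda_iM_{ii})+C(\Phi,\lambda)\,e^2.$$

## 3 The relaxed problem

In this section we allow the container to have pieces at infinite distance from each other. Let $X:=\mathbb R^d\times\mathbb N$ be a disjoint union of copies of $\mathbb R^d$, which we call sheets. The definitions of $\mathcal V(\Omega)$, $\lambda_i(\Omega)$ and $\Phi(\Omega)$ extend to $\Omega\subset X$, and so do (2.1), the lower bound on $\lambda_1$ and Lemma 2.3. The spectrum of $\Omega$ is the union of the spectra of its sheets.

### 3.1 First properties of the minimization problem

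As in [2], we use dilations to remove the volume constraint. Set
$$J(\Omega):=\Phi(\Omega)+|\Omega|,\qquad F_X(V):=\inf\{\Phi(\Omega):\ \Omega\subset X,\ |\Omega|=V\}.$$

**Lemma 3.1.** *There is $V_*>0$ such that the minimizers of $J$ are exactly the minimizers for $F_X(V_*)$. If $J(\Omega_n)\to\inf J$, then $|\Omega_n|\to V_*$.*

*Proof.* Since $\Phi(t\Omega)=t^{-2}\Phi(\Omega)$, we have $F_X(V)=V^{-2/d}F_X(1)$, where $0<F_X(1)<\infty$. The function $V\mapsto F_X(V)+V$ is strictly convex and tends to infinity at $0$ and at $\infty$. Its minimum point $V_*$ has the required properties. ∎

We will need to perturb the volume term by a weight.

**Proposition 3.2.** *Let $a:X\to[1/2,1]$ be smooth and equal to $1$ outside a compact set. Then*
$$J_a(\Omega):=\Phi(\Omega)+\int_\Omega a$$
*has a minimizer among subsets of $X$. Every minimizer has positive volume on at most $k$ sheets.*

*Proof.* Let $\Omega_n$ be a minimizing sequence, and let $U_n=(u_1^n,\dots,u_k^n)$ be its first $k$ orthonormal eigenfunctions. The volumes are bounded, $U_n$ is bounded in $H^1$, and we may assume that $\lambda_i(\Omega_n)\to\mu_i\in(0,\infty)$.

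Tile $X$ by unit cubes. Choose distinct cubes $Q_{n,1},Q_{n,2},\dots$, including all those that meet $\Omega_n$ in positive measure, so that $|\Omega_n\cap Q_{n,j}|$ is non-increasing in $j$. Then $|\Omega_n\cap Q_{n,j}|\lesssim1/j$, and (2.1) gives
$$\sum_{j>N}\int_{Q_{n,j}}|U_n|^2\lesssim N^{-1/d}\qquad\text{uniformly in }n.\tag{3.1}$$
Along a subsequence, the distance between $Q_{n,i}$ and $Q_{n,j}$ either stays bounded or tends to infinity, for every pair $i,j$. The first alternative is an equivalence relation on the indices. We may assume the same dichotomy for the distance from $Q_{n,j}$ to the origin of each of the finitely many sheets on which $a\not\equiv1$.

A class that stays close to one of these origins is assigned to that sheet and is not moved. Every other class is assigned to a sheet of its own on which $a\equiv1$, and is translated so that one of its cubes lies at the origin. Along a further subsequence, the corresponding translates of $U_n$ converge weakly in $H^1$, in $L^2_{loc}$ and almost everywhere. The limits define solenoidal fields $U=(u_1,\dots,u_k)$ on $X$, where we set $U:=0$ on unused sheets.

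Balls of fixed radius around finitely many different classes are disjoint for large $n$. Lower semicontinuity, Fatou's lemma and (3.1) therefore give, for all $b\in\mathbb R^k$,
$$\int\Big|\sum_ib_i\nabla u_i\Big|^2\le\sum_i\mu_ib_i^2,\qquad\int\Big|\sum_ib_iu_i\Big|^2=|b|^2,\qquad\int_{\{U\ne0\}}a\le\liminf_n\int_{\Omega_n}a.$$
Hence $\lambda_i(\{U\neq0\})\le\mu_i$ for $i\le k$, and $\{U\ne0\}$ is a minimizer. Finally, the first $k$ eigenvalues of any set are carried by at most $k$ sheets, and the other sheets can be discarded without changing $\Phi$. ∎

### 3.2 Regularity of minimizers

The Lipschitz constant obtained in the next proposition may blow up as $\Phi$ approaches $\lambda_k$. The bound on the vorticity does not.

**Proposition 3.3.** *Let $\Phi$ be regular, and let $\Omega$ minimize $J_a$, with eigenvalues $\lambda_i$ and orthonormal eigenfunctions $u_i$. Set*
$$\xi_i:=\partial_i\Phi(\lambda),\qquad w_i:=\sqrt{\xi_i}\,u_i,\qquad W:=(w_1,\dots,w_k).$$
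*Then $W$ is Lipschitz continuous. Moreover, there is a constant $C_0$, depending only on $d$ and on upper bounds for $\lambda_k$ and $\Phi(\Omega)$, such that the vorticity of each $w_i$ is bounded by $C_0$, and*
$$\int_\Omega\operatorname{div}(aY)\le C_0\int\Big[\big(|\nabla W|^2+|W|^2\big)|\nabla Y|+|W||\nabla W||\nabla^2Y|\Big]\tag{3.2}$$
*for all $Y\in C_c^\infty(X;\mathbb R^d)$.*

*Proof.* By homogeneity, $\int|\nabla W|^2=\sum_i\xi_i\lambda_i=\Phi(\Omega)$. We write $\mathcal Q_i(v):=\int(|\nabla v|^2-\lambda_i|v|^2)$, so that $\mathcal Q_i(u_i)=0$. The radii $r_0$ and $r_1$ below may depend on all the data, but not on the center of the ball.

*Step 1: adding a ball.* Let $B=B_r(x)$ with $r\le r_0$. If $r_0$ is small, then $\mathcal Q_i(\varphi)\ge\frac12\int|\nabla\varphi|^2$ on $H^1_0(B)$. Let $\varphi_i$ minimize $\mathcal Q_i(u_i+\varphi)$ among solenoidal $\varphi\in H_0^1(B)$. Then $v_i:=u_i+\varphi_i$ belongs to $\mathcal V(\Omega\cup B)$, it is a $\lambda_i$-solution in $B$, and $\mathcal Q_i(v_i)=-\mathcal Q_i(\varphi_i)$. Furthermore,
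$$\|\nabla\varphi_i\|_{L^2}\lesssim\delta(r):=\sup_{y}\sum_j\|u_j\|_{H^1(B_r(y))},$$
and $\delta(r)\to0$ as $r\to0$. In Lemma 2.3 we thus have $e^2\lesssim\delta(r)^2\sum_i\int|\nabla\varphi_i|^2$. As all $\xi_i$ are positive, this error is absorbed if $r_0$ is small, and
$$\Phi(\Omega\cup B)\le\Phi(\Omega)-\frac14\sum_i\xi_i\int|\nabla\varphi_i|^2.$$
With $H:=(\sqrt{\xi_i}\,v_i)_i$, minimality gives
$$\langle|\nabla W-\nabla H|^2\rangle_B\le4\theta,\qquad\text{where }\theta=\theta(x,r):=\frac{|B\setminus\Omega|}{|B|}.\tag{3.3}$$

*Step 2: decay of the oscillation.* Set
$$A(x,r):=\langle\nabla W\rangle_{B},\qquad E(x,r):=\langle|\nabla W-A(x,r)|^2\rangle_B^{1/2},\qquad N:=E+r|A|.$$
We may assume that $r_0\le1$ and $\lambda_kr_0\le1$. By (3.3) and Lemma 2.1 applied to $H$, we have for $\tau\le1/2$
$$E(x,\tau r)\le C(d)\,\tau\big(N(x,r)+\theta^{1/2}\big)+2\tau^{-d/2}\theta^{1/2}.$$
We also have
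$$|A(x,\tau r)-A(x,r)|\le\tau^{-d/2}E(x,r).\tag{3.4}$$
Choosing first $\tau=\tau(d)$ and then $r_0$ small, we get
$$N(x,\tau r)\le\tfrac14N(x,r)+C_1\theta(x,r)^{1/2},\qquad C_1=C_1(d).\tag{3.5}$$
Now $\theta\le1$, and $N$ is bounded on $X\times[\tau r_0,r_0]$. By iteration, there is $r_1\in(0,r_0)$ such that $N(x,r)\le2C_1$ for all $x$ and all $r\le r_1$.

Since $\nabla W=0$ a.e. outside $\Omega$, we have $\theta^{1/2}|A|\le E$. If $|A(x,r)|\ge4C_1$, then (3.5) therefore improves to $N(x,\tau r)\le\frac12N(x,r)$. Let $L:=4C_1(1+\tau^{-d/2})$, and consider the open set
$$G:=\{x:\ |A(x,r)|>L\text{ for some }r\le r_1\}.$$
For such $x$ and $r$, induction and (3.4) give $N(x,\tau^jr)\le2^{1-j}C_1$ and $|A(x,\tau^jr)|\ge4C_1$ for all $j$. By Lebesgue's theorem, $\nabla W\ne0$ a.e. in $G$, so that $|G\setminus\Omega|=0$. Consequently, $w_i$ is a $\lambda_i$-solution in $G$. Outside $G$ we have $|\nabla W|\le L$ a.e.

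*Step 3: bounds in $G$.* Let $x\in G$, let $y\notin G$ be a nearest point, and set $s:=|x-y|$. If $s\le r_1/2$, then $\langle|\nabla W|^2\rangle_{B_{2s}(y)}\le L^2+4C_1^2$. Lemma 2.1 in $B_s(x)$, with the zero matrix, yields $|\nabla W(x)|\le L'$ for some $L'=L'(d)\ge L$. If $s>r_1/2$, it yields $|\nabla W(x)|\lesssim r_1^{-d/2}\|\nabla W\|_{L^2}$. Hence $W$ is Lipschitz continuous.

Let $z$ be an entry of the vorticity of $w_i$. Define $\zeta:=\max\{z,2L'\}$ in $G$ and $\zeta:=2L'$ elsewhere. This function is constant in a neighborhood of $X\setminus G$. By (2.2), it satisfies $-\Delta\zeta\le\lambda_i\zeta$ on all of $X$. The local maximum principle gives
$$\zeta(x)\le C(d,\lambda_k)\|\zeta\|_{L^2(B_1(x))}\le C(d,\lambda_k)\big(1+\Phi(\Omega)^{1/2}\big).$$
As the vorticity is antisymmetric, this bounds it from both sides.

*Step 4: inner variations.* Let $T_t:=\mathrm{id}+tY$, and define $u_i^t$ by the Piola transform
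$$u_i^t\circ T_t=\frac{\nabla T_t}{\det\nabla T_t}\,u_i.$$
Then $u_i^t\in\mathcal V(T_t(\Omega))$. After a change of variables, the matrices in Lemma 2.3 are smooth in $t$, so that $e=O(t)$. Minimality for both signs of $t$ gives
$$\int_\Omega\operatorname{div}(aY)=-\sum_i\xi_i\frac{d}{dt}\Big|_{t=0}\mathcal Q_i(u_i^t).$$
With $P:=\nabla Y-(\operatorname{div}Y)\mathrm{Id}$, the derivative equals
$$\int\Big[2\nabla u_i:\big(\nabla(Pu_i)-\nabla u_i\nabla Y\big)-2\lambda_iu_i\cdot Pu_i+\big(|\nabla u_i|^2-\lambda_i|u_i|^2\big)\operatorname{div}Y\Big],$$
and (3.2) follows. ∎

## 4 Solutions with bounded vorticity

Minimality is not used in this section. We call a solenoidal field $w\in H^1(\mathbb R^d;\mathbb R^d)$ a *tame $\lambda$-solution* if

* its vorticity is bounded, so that $w$ is continuous by Lemma 2.2;
* the open set $O:=\{w\ne0\}$ has finite volume;
* $w$ is a $\lambda$-solution in $O$.

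We fix any pressure $p$ on $O$. Constants may now depend on $w$, $\lambda$ and $p$.

### 4.1 Estimates on the pressure

For $x\in O$ set
$$\rho(x):=\operatorname{dist}(x,\mathbb R^d\setminus O),\qquad D_w(x):=\langle|\nabla w|^2\rangle_{B_{\rho(x)/2}(x)}^{1/2}.$$
Since $|O|<\infty$, the function $\rho$ is bounded and the sets $\{\rho\ge\varepsilon\}$ are compact. For fixed $y$, all points $x$ with $|x-y|<\rho(x)/2$ lie in $B_{\rho(y)}(y)$ and satisfy $\rho(x)\ge2\rho(y)/3$. By Fubini's theorem, a weight $\gamma>0$ thus satisfies
$$\int_O\gamma D_w^2\lesssim\int_O\gamma|\nabla w|^2\qquad\text{if }\gamma(x)\lesssim\gamma(y)\text{ whenever }|x-y|<\rho(x)/2.\tag{4.1}$$
Applying (2.3) with a nearest zero of $w$, we find
$$|w|\lesssim\rho\,(1+D_w),\qquad\text{and hence}\qquad |w|/\rho\in L^2(O).\tag{4.2}$$
The cut-off functions $\eta_\varepsilon:=\min\{1,(\rho/\varepsilon-1)_+\}$ have compact support in $O$, and $|\nabla\eta_\varepsilon|\le2\rho^{-1}\chi_{\{\rho<2\varepsilon\}}$. Therefore
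$$|w||\nabla\eta_\varepsilon|\to0\quad\text{in }L^2(O)\text{ and in }L^1(O).\tag{4.3}$$

The next lemma says that there is no net flux through the level sets of a function $q$. It requires no integrability of $q$ itself.

**Lemma 4.1.** *Let $w$ be a tame solution, and let $q\in C^1(O)$ satisfy $|w||\nabla q|\in L^1(O)$. Then, for every bounded continuous $g:\mathbb R\to\mathbb R$,*
$$\int_Og(q)\,w\cdot\nabla q=0.$$

*Proof.* By dominated convergence, we may assume that $g$ has compact support. It then has a bounded primitive $\Gamma$. Since $w$ is solenoidal,
$$0=\int_O w\cdot\nabla\big(\eta_\varepsilon\Gamma(q)\big)=\int_O\eta_\varepsilon\, g(q)\,w\cdot\nabla q+\int_O\Gamma(q)\,w\cdot\nabla\eta_\varepsilon.$$
We conclude by (4.3). ∎

**Proposition 4.2.** *Let $w$ be a tame $\lambda$-solution. Then*
$$|p|\lesssim\log\Big(2+\frac1{|w|}\Big)\qquad\text{in }O.\tag{4.4}$$
*Moreover, every bounded Lipschitz function $\zeta$ on $\mathbb R^d$ satisfies*
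$$\int\zeta\big(|\nabla w|^2-\lambda|w|^2\big)=\int_O\big(p\,w\cdot\nabla\zeta-\nabla w:(w\otimes\nabla\zeta)\big).\tag{4.5}$$
*In particular, $\int|\nabla w|^2=\lambda\int|w|^2$.*

*Proof. Step 1: the pressure gradient.* By (2.2) and interior estimates, $|\nabla\omega|\lesssim\|\omega\|_{L^\infty}/\rho$. By Lemma 2.1, also $|\nabla\omega|\lesssim D_w/\rho$. Since $w$ and $\rho$ are bounded, (2.2) gives
$$|\nabla p|\lesssim\frac1\rho\qquad\text{and}\qquad|\nabla p|\lesssim\frac{D_w}{\rho}+|w|.\tag{4.6}$$
We combine (4.2) with the first bound where $D_w\ge1$, and with the second one where $D_w<1$. This yields
$$|w||\nabla p|\lesssim D_w+|w|.\tag{4.7}$$
In particular, $|w||\nabla p|\in L^2(O)\subset L^1(O)$.

*Step 2: the pressure as a weight.* For $0<\delta\le1$ and $T>0$, set
$$\gamma:=\exp\big(\delta\min\{|p|,T\}\big).$$
Then $|\nabla\gamma|\le\delta\gamma|\nabla p|$. By the first bound in (4.6), the estimate (4.1) holds with a constant independent of $\delta$ and $T$.

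We test $-\Delta w+\nabla p=\lambda w$ with $\eta_\varepsilon\gamma w$ and let $\varepsilon\to0$, using (4.3) and (4.7). The pressure term $\int\gamma\,w\cdot\nabla p$ vanishes by Lemma 4.1. Hence
$$\int_O\gamma|\nabla w|^2\le\lambda\int_O\gamma|w|^2+\delta\int_O\gamma|\nabla w||w||\nabla p|\le\lambda\int_O\gamma|w|^2+C\delta\int_O\gamma\big(|\nabla w|^2+|w|^2\big),$$
where we used (4.7) and (4.1). We fix $\delta$ with $C\delta\le1/2$ and obtain $\int\gamma|\nabla w|^2\lesssim\int\gamma|w|^2$.

By (4.3) and (4.7), the function $f:=\gamma^{1/2}|w|$ belongs to $H^1_0(O)$. Using (4.7) and (4.1) once more, we get
$$\|f\|_{H^1}^2\lesssim\int_O\gamma\big(|\nabla w|^2+|w|^2\big)\lesssim\int_Of^2,$$
uniformly in $T$. Choose a compact set $K\subset O$, independent of $T$, with $|O\setminus K|$ so small that (2.1) gives $\int_{O\setminus K}f^2\le\frac12\int_Of^2$. Then $\int_Of^2\le2\int_Kf^2$. Since $p$ is bounded on $K$, letting $T\to\infty$ shows that
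$$\int_Oe^{\delta|p|}|w|^2<\infty.\tag{4.8}$$

*Step 3: conclusion.* Let $x\in O$. Since $w\in C^{0,1/2}$, there is $c>0$, independent of $x$, such that the ball of center $x$ and radius $c|w(x)|^2$ lies in $B_{\rho(x)/2}(x)$ and $|w|\ge|w(x)|/2$ on it. By (4.6), $|p-p(x)|\lesssim1$ on this ball. Thus (4.8) gives $e^{\delta|p(x)|}|w(x)|^{2+2d}\lesssim1$, which is (4.4).

In particular, $|p||w|$ is bounded. Let $p_T$ be the truncation of $p$ at the levels $\pm T$. In the identity $\int w\cdot\nabla(\eta_\varepsilon\zeta p_T)=0$, we let first $\varepsilon\to0$ and then $T\to\infty$. This gives $\int_O\zeta\,w\cdot\nabla p=-\int_Op\,w\cdot\nabla\zeta$. Testing the equation with $\eta_\varepsilon\zeta w$ now proves (4.5). ∎

### 4.2 Boundedness of the support

The identity (4.5) controls the dissipation in the tail of the domain, and inner variations control the volume of the tail by its dissipation.

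**Proposition 4.3.** *Let $\Omega\subset\mathbb R^d$ have finite volume, let $w_1,\dots,w_k\in\mathcal V(\Omega)$ be tame solutions, and set $W:=(w_1,\dots,w_k)$. Assume that*
$$\int_\Omega\operatorname{div}Y\lesssim\int\Big[\big(|\nabla W|^2+|W|^2\big)|\nabla Y|+|W||\nabla W||\nabla^2Y|\Big]\tag{4.9}$$
*for all $Y\in C_c^\infty(\mathbb R^d;\mathbb R^d)$. Then $\Omega$ is bounded.*

*Proof.* Let $\beta:=1/(4d)$, $R\ge1$, $0<h\le1$, and
$$m(R):=|\Omega\setminus B_R|+\int_{|x|>R}|\nabla W|^2.$$
By Hölder continuity, $W$ does not vanish on the ball of center $x$ and radius $c|W(x)|^2$. If $|x|\ge R$, at least half of this ball lies outside $B_R$, so that $|W(x)|^{2d}\lesssim m(R)$. Let $p_i$ be the pressure of $w_i$, extended by zero. By (4.4),
$$|w_i|(1+|p_i|)\lesssim|w_i|^{1/2}\lesssim m(R)^\beta\qquad\text{outside }B_R.$$
Since $\int_{|x|>R}|\nabla W|\le m(R)$, it follows that
$$\int_{|x|>R}\Big(|W|^2+|W||\nabla W|+\sum_i|p_i||w_i|\Big)\lesssim m(R)^{1+\beta}.\tag{4.10}$$
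We use (4.5) with $\zeta:=\min\{1,(|x|-R)_+/h\}$ and obtain
$$\int_{|x|>R+h}|\nabla W|^2\lesssim h^{-1}m(R)^{1+\beta}.\tag{4.11}$$

Next, let $\psi$ be smooth and convex, with $\psi=0$ on $[0,R+h]$, $\psi'=1$ on $[R+2h,\infty)$ and $\psi''\lesssim1/h$. The field $Y(x):=\psi(|x|)x/|x|$ vanishes in $B_{R+h}$ and satisfies
$$\operatorname{div}Y\ge\chi_{\{|x|>R+2h\}},\qquad|\nabla Y|\lesssim1,\qquad|\nabla^2Y|\lesssim1/h.$$
It is admissible in (4.9). Indeed, as $|Y|\le|x|$, cutting it off between the radii $\ell$ and $2\ell$ keeps its first two derivatives bounded, and dominated convergence applies as $\ell\to\infty$. From (4.9)–(4.11) we get $|\Omega\setminus B_{R+2h}|\lesssim h^{-1}m(R)^{1+\beta}$. Altogether,
$$m(R+2h)\le C_*h^{-1}m(R)^{1+\beta}.$$

Choose $R_0\ge1$ with $2C_*m(R_0)^\beta\le1$. As long as $m(R_j)>0$, set $h_j:=2C_*m(R_j)^\beta$ and $R_{j+1}:=R_j+2h_j$. Then $m(R_j)\le2^{-j}m(R_0)$, so that $\sum_jh_j<\infty$. Hence $m$ vanishes at a finite radius. ∎

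## 5 Minimizers in the whole space

### 5.1 Existence and boundedness of minimizers

**Theorem 5.1.** *Let $d\ge2$, $k\ge1$ and $V>0$, and let $\Phi$ satisfy (1.2). Then (1.1) has a minimizer, and every minimizer is bounded. In particular, this holds for $\Phi=\lambda_k$.*

*Proof.* Let $\Omega\subset X$ be any minimizer of $J$. One exists by Proposition 3.2. We first show that $\Omega$ is bounded on each sheet.

*Step 1: approximation.* Choose $\phi_n\in C_c^\infty(X;[0,1])$ with $\phi_n\to\chi_\Omega$ in $L^1$. Then choose $\varepsilon_n\in(0,1/2)$ with $\varepsilon_n(1+\|\nabla\phi_n\|_{L^\infty})\to0$, and set $a_n:=1-\varepsilon_n\phi_n$. By (2.4), there are regular $\Phi_n$ with $|\Phi_n-\Phi|\le\varepsilon_n^2\Phi$. Let $\Omega_n$ be a minimizer given by Proposition 3.2 for $\Phi_n$ and $a_n$.

Comparison with $\Omega$ shows that $\Phi(\Omega_n)$ and $|\Omega_n|$ are bounded, and that
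$$0\le J(\Omega_n)-J(\Omega)\le\varepsilon_n\Big(\int_{\Omega_n}\phi_n-\int_\Omega\phi_n\Big)+C\varepsilon_n^2.$$
Thus $J(\Omega_n)\to J(\Omega)$, and $|\Omega_n|\to V_*=|\Omega|$ by Lemma 3.1. Dividing by $\varepsilon_n$, we also find $\liminf_n|\Omega_n\cap\Omega|\ge|\Omega|$. Hence $\chi_{\Omega_n}\to\chi_\Omega$ in $L^1(X)$.

*Step 2: passage to the limit.* Along a subsequence, $\lambda_i(\Omega_n)\to\mu_i\in(0,\infty)$ for $i\le k$. Fix a sheet, and let $W_n=(w_1^n,\dots,w_k^n)$ be the restriction to it of the fields from Proposition 3.3. These are bounded in $H^1$, and their vorticities are uniformly bounded. By Lemma 2.2, a subsequence converges weakly in $H^1$ and locally uniformly to some $W=(w_1,\dots,w_k)$ with bounded vorticities. By (2.1) and Step 1, the convergence is strong in $L^2(\mathbb R^d)$, and $W=0$ a.e. outside $\Omega$.

A compact subset of $\{w_i\ne0\}$ is contained in $\{w_i^n\ne0\}$ for large $n$, and hence in $\Omega_n$ up to a null set. Solenoidal test fields supported there are admissible in the equation for $w_i^n$. It follows that $w_i$ is a tame $\mu_i$-solution. By Proposition 4.2,
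$$\int|\nabla w_i^n|^2=\lambda_i(\Omega_n)\int|w_i^n|^2\ \longrightarrow\ \mu_i\int|w_i|^2=\int|\nabla w_i|^2.$$
Therefore $W_n\to W$ strongly in $H^1$. Since $a_n\to1$ in $C^1$ and $C_0$ does not depend on $n$, the inequality (3.2) passes to the limit and gives (4.9). By Proposition 4.3, $\Omega$ is bounded on the chosen sheet.

*Step 3: return to $\mathbb R^d$.* By Proposition 3.2, $\Omega$ occupies at most $k$ sheets. As the pieces are bounded, we can place disjoint translates of them in $\mathbb R^d$. Their union $\Omega'$ has volume $V_*$, and $\lambda_i(\Omega')\le\lambda_i(\Omega)$ for all $i$. Hence
$$F(V_*)\le\Phi(\Omega')\le F_X(V_*)\le F(V_*).$$
Thus $\Omega'$ solves (1.1) for $V=V_*$, and its dilates solve (1.1) for every $V$.

Conversely, since $F=F_X$, any minimizer of (1.1) becomes a minimizer of $J$ on $X$ after a dilation. It is bounded by Steps 1 and 2. ∎

**Remark 5.2.** Let $u_1,\dots,u_k$ be the quasi-continuous representatives of the eigenfunctions of a minimizer $\Omega$. The quasi-open set $\tilde\Omega:=\bigcup_i\{u_i\ne0\}$ is contained in $\Omega$ up to a null set and has the same first $k$ eigenvalues. By Lemma 3.1, it agrees with $\Omega$ up to a null set. Since $u_i\in H_0^1(\tilde\Omega)$, Theorem 5.1 also holds in the class of quasi-open sets, with eigenvalues defined by the solenoidal fields in $H^1_0$.

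### 5.2 More qualitative results

For an open set $O$, the Stokes operator is often defined on the $H^1$-closure $\mathcal V_0(O)$ of the solenoidal fields in $C_c^\infty(O;\mathbb R^d)$. This space can be smaller than the space of solenoidal fields in $H_0^1(O)$ (see [12]), which in turn is contained in $\mathcal V(O)$. We denote the eigenvalues on $\mathcal V_0(O)$ by $\lambda_i^0(O)\ge\lambda_i(O)$, and the corresponding value of $\Phi$ by $\Phi^0(O)$.

**Proposition 5.3.**

(i) *If $\Phi$ is regular, then every minimizer of (1.1) agrees up to a null set with a bounded open set $O$. This set has at most $k$ connected components, and $\lambda_i^0(O)=\lambda_i(O)$ for $i\le k$.*

(ii) *For every $\Phi$ satisfying (1.2), $F(V)$ is the infimum of $\Phi^0$ over smooth bounded open sets of volume $V$. In particular, an open set that is optimal for any of the three definitions is bounded.*

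*Proof.* We first show that a tame solution $w$ belongs to $\mathcal V_0(\{w\ne0\})$. Let $\bar w$ be its projection onto this space for the product $\int\nabla u:\nabla v$. Then $z:=w-\bar w$ is a $0$-solution in $\{w\neq0\}$, with some pressure $q$. Lemma 2.1 gives $|\nabla q|\lesssim D_z/\rho$, and $D_z\in L^2$ as in (4.1). By (4.2), $|w||\nabla q|$ is integrable. Testing the equation for $z$ with $\eta_\varepsilon w$ and using Lemma 4.1, we find
$$\int|\nabla z|^2=\int\nabla z:\nabla w=-\int_{\{w\ne0\}} w\cdot\nabla q=0.$$
Hence $w=\bar w$.

(i) After a dilation, the minimizer $\Omega$ minimizes $J$ on $X$. By Proposition 3.3, its eigenfunctions $u_1,\dots,u_k$ are Lipschitz continuous, and therefore tame. The set $O:=\bigcup_i\{u_i\ne0\}$ is open. It agrees with $\Omega$ up to a null set by Remark 5.2, and it is bounded by Theorem 5.1. We have just seen that $u_i\in\mathcal V_0(O)$, so that $\lambda_i^0(O)=\lambda_i(O)$ for $i\le k$.

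The space $\mathcal V_0(O)$ is the orthogonal sum of the corresponding spaces of the components. Its first $k$ eigenvalues are thus carried by at most $k$ components. Removing any further component would decrease $J$.

(ii) Let first $\Phi$ be regular, and let $O$ be as in (i). We approximate the $u_i$ in $H^1$ by smooth solenoidal fields supported in a smooth open set $O'\Subset O$. Then $\Phi^0(O')\le F(V)+o(1)$, and dilating $O'$ to volume $V$ only decreases $\Phi^0$. The general case follows from (2.4). Consequently, an open set that is optimal for one of the three definitions solves (1.1), and Theorem 5.1 applies. ∎

We finally show that, for the first eigenvalue, the pressure estimate also limits thin pipes at small scales.

**Proposition 5.4.** *Let $O=\{u\ne0\}$ be a minimizer of $\lambda_1$ as in Proposition 5.3. There is $c>0$, depending on $O$, such that*
$$|O\cap B_r(x_0)|\ge c\,\frac{r^d}{|\log r|^d}\qquad\text{for all }x_0\in\overline O\text{ and }0<r\le\tfrac12.$$

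*Proof.* It suffices to consider small $r$. We may assume that $O$ minimizes $J$ and that $\int|u|^2=1$.

We claim that, for $x\in O$ with $\rho=\rho(x)$ small and $B:=B_\rho(x)$,
$$\rho^d\lesssim\int_B|\nabla u|^2.\tag{5.1}$$
Let $\sigma$ be a cut-off function with $\sigma=0$ in $B':=B_{\rho/2}(x)$, $\sigma=1$ outside $B$ and $|\nabla\sigma|\lesssim1/\rho$. The function $u\cdot\nabla\sigma$ has mean zero. By Bogovskii's theorem [9, Section III.3], it is the divergence of a field $b\in H^1_0(B\setminus\overline{B'})$ with $\|\nabla b\|_{L^2}\lesssim\|u\cdot\nabla\sigma\|_{L^2}$. Since $B\subset O$, the field $\sigma u-b$ belongs to $\mathcal V(O\setminus B')$. Using it as a test field in $J(O)\le J(O\setminus B')$, we get
$$\rho^d\lesssim\int_B\big(|\nabla u|^2+\rho^{-2}|u|^2\big).$$
As $u$ is Lipschitz continuous and vanishes at a point of $\partial B$, Morrey's inequality gives
$$\rho^{-2}\sup_B|u|^2\lesssim\langle|\nabla u|^{2d}\rangle_B^{1/d}\lesssim\langle|\nabla u|^2\rangle_B^{1/d}.$$
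These two estimates imply $\langle|\nabla u|^2\rangle_B\gtrsim1$, which is (5.1).

Set $\alpha(s):=|O\cap B_s(x_0)|^{1/d}$, which is positive for $s>0$. Suppose that $\alpha(r)\le\varepsilon r/|\log r|$ for a small $\varepsilon$. Let $s\in[r/2,r]$ and write $\alpha=\alpha(s)$. In $O\cap B_s(x_0)$ we have $\rho\lesssim\alpha$. Hence $|u|\lesssim\alpha$ there, and $|u|(1+|p|)\lesssim\alpha|\log\alpha|$ by (4.4).

Let $h:=K\alpha|\log\alpha|$ with a large constant $K$. We apply Vitali's covering lemma to the balls $B_{\rho(x)}(x)$ with $x\in O\cap B_{s-2h}(x_0)$, and use (5.1). We then use (4.5) with a cut-off function between $B_{s-h}(x_0)$ and $B_s(x_0)$. This gives
$$\alpha(s-2h)^d\lesssim\int_{B_{s-h}(x_0)}|\nabla u|^2\lesssim\frac{\alpha|\log\alpha|}{h}\,\alpha^d=\frac{\alpha^d}{K}.$$
We fix $K$ so that $\alpha(s-2h)\le\alpha(s)/2$, and iterate from $s=r$. The total loss of radius is at most
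$$CK\alpha(r)|\log\alpha(r)|\lesssim\varepsilon|\log\varepsilon|\,r,$$
which is less than $r/2$ if $\varepsilon$ is small. Then $\alpha(r/2)=0$, a contradiction. ∎

## References

[1] J. Andersson, E. Lindgren, H. Shahgholian, Optimal regularity for the no-sign obstacle problem, *Comm. Pure Appl. Math.* 66 (2013).

[2] P. Bella, M. Goldman, B. Zwicknagl, Study of island formation in epitaxially strained films on unbounded domains, *Arch. Ration. Mech. Anal.* 218 (2015).

[3] D. Bucur, Minimization of the $k$-th eigenvalue of the Dirichlet Laplacian, *Arch. Ration. Mech. Anal.* 206 (2012).

[4] D. Bucur, D. Mazzoleni, A. Pratelli, B. Velichkov, Lipschitz regularity of the eigenfunctions on optimal domains, *Arch. Ration. Mech. Anal.* 216 (2015).

[5] G. Buttazzo, G. Dal Maso, An existence result for a class of shape optimization problems, *Arch. Ration. Mech. Anal.* 122 (1993).

[6] M. Cicalese, G. P. Leonardi, A selection principle for the sharp quantitative isoperimetric inequality, *Arch. Ration. Mech. Anal.* 206 (2012).

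[7] G. De Philippis, J. Hirsch, M. Nahon, Optimal regularity for vectorial, higher order and non-minimizing Bernoulli problems, arXiv:2609.12180 (2026).

[8] D. De Silva, O. Savin, Almost minimizers of the one-phase free boundary problem, *Comm. Partial Differential Equations* 45 (2020).

[9] G. P. Galdi, *An Introduction to the Mathematical Theory of the Navier–Stokes Equations*, 2nd ed., Springer, 2011.

[10] M. Goldman, M. Novaga, Volume-constrained minimizers for the prescribed curvature problem in periodic media, *Calc. Var. Partial Differential Equations* 44 (2012).

[11] A. Henrot, I. Mazari-Fouquer, Y. Privat, Is the Faber–Krahn inequality true for the Stokes operator?, *Calc. Var. Partial Differential Equations* 63 (2024).

[12] J. G. Heywood, On uniqueness questions in the theory of viscous flow, *Acta Math.* 136 (1976).

[13] H. Knüpfer, C. B. Muratov, M. Novaga, Low density phases in a uniformly charged liquid, *Comm. Math. Phys.* 345 (2016).

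[14] M. Korobkov, K. Pileckas, R. Russo, Solution of Leray's problem for stationary Navier–Stokes equations in plane and axially symmetric spatial domains, *Ann. of Math.* 181 (2015).

[15] D. Kriventsov, F. Lin, Regularity for shape optimizers: the degenerate case, *Comm. Pure Appl. Math.* 72 (2019).

[16] A. S. Lewis, H. S. Sendov, Twice differentiable spectral functions, *SIAM J. Matrix Anal. Appl.* 23 (2001).

[17] D. Mazzoleni, A. Pratelli, Existence of minimizers for spectral problems, *J. Math. Pures Appl.* 100 (2013).
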